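\documentclass[12pt]{amsart}

\usepackage{times}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{mainthm}{Main Theorem}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\numberwithin{equation}{section}

\def\rrr{\mathbb{R}}
\def\zzz{\mathbb{Z}}
\def\ccc{\mathbb{C}}
\def\mass{\mathbf{M}}
\def\co{\colon\thinspace}
\def\res{\mathbin{\llcorner}}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\isom}{Isom}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\fillrad}{FillRad}
\DeclareMathOperator{\fillvol}{Fill}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\lip}{Lip}
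\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\ric}{Ric}

\begin{document}

\title[Symmetry without curvature bounds]{Symmetry without curvature bounds: a polynomial Jordan theorem for Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 53C23; Secondary: 57S15, 49Q15}

\begin{abstract}
The isometry group of a closed orientable Riemannian $n$--manifold is shown to have a subgroup which embeds in a unitary group depending only on $n$, and whose index is polynomial in the ratio of the volume to the $n$th power of the filling radius. No assumption is made on curvature, diameter or topology. In particular, the symmetry degree is upper semicontinuous when the volume is bounded above, the filling radius is bounded below and the limit group is Lie.
\end{abstract}

\maketitle

\section{Introduction}

Harvey \cite{harvey} showed that compact groups of isometries of a non-collapsing sequence of Alexandrov spaces eventually embed in the isometry group of the limit, and asked how far the lower curvature bound can be weakened.
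One consequence of such an embedding is that the finite groups involved obey Jordan's theorem uniformly: they have abelian subgroups of bounded index.

This article shows that, for Riemannian manifolds, uniform control of symmetry needs no curvature bound at all, and that the control is polynomial.
Non-collapsing is measured by Gromov's filling radius \cite{gromov}, through the scale-invariant quantity
$$V(M) = 2 + \frac{\vol M}{(\fillrad M)^n}.$$

\begin{mainthm}
For each $n \geq 2$ there are constants $c=c(n)$ and $N=N(n)$ such that the following hold for every closed connected orientable Riemannian $n$--manifold $M$.
\begin{enumerate}
\item $\isom M$ has a closed subgroup of index at most $V(M)^c$ which embeds in $\mathrm{U}(N)$.
\item Every finite subgroup of $\isom M$ has an abelian subgroup of index at most $V(M)^c$ which is generated by at most $N$ elements.
\end{enumerate}
\end{mainthm}

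The filling radius may be replaced by the injectivity radius or, for essential manifolds, by the systole (Corollary \ref{c:systole}).
Polynomial growth cannot be improved upon, and the exponent must be at least $\lfloor n/2 \rfloor$ (Proposition \ref{p:sharp}).
Nor can the index be bounded by the topology of $M$, since Jordan's theorem fails for the diffeomorphism group of $T^2 \times S^2$ \cite{cps}.

The closest earlier results assume a lower Ricci curvature bound.
For non-collapsing sequences with such a bound, small subgroups were excluded by Pan and Rong \cite{panrong}, uniform Jordan theorems were obtained by Mazur, Rong and Wang \cite{mrw} and by Santos-Rodr\'iguez and Zamora \cite{sz}, and semicontinuity of the symmetry degree was extended to non-compact groups in \cite{nsz}; see also \cite{zamora}.
Van Limbeek \cite{vl} bounded isometry groups in terms of Ricci curvature, injectivity radius and diameter.
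Some of these results cover singular or non-compact spaces, which are not treated here.
All of them concern classes which are precompact in the Gromov--Hausdorff topology.
A bound on $V(M)$ gives no such precompactness, and allows infinitely many topological types.

The Main Theorem is also new under a Ricci curvature bound, where it gives an index which is polynomial in the inverse of the volume (Corollary \ref{c:ricci}).
It does not settle the conjecture of Fukaya and Yamaguchi \cite{fy} that, for fundamental groups in non-negative sectional curvature, the index depends on the dimension alone.
The constants $c$ and $N$ are not computed.

The central step is Theorem \ref{t:points}, which finds $n+1$ points of $M$ such that any group almost fixing them has polynomially bounded order.
This is a local, quantitative form of Newman's theorem \cite{newman}.
It yields semicontinuity of symmetry without curvature bounds (Corollary \ref{c:semicont}).
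The Main Theorem is deduced from it using the structure theory of approximate groups of Breuillard, Green and Tao \cite{bgt}.

\section{Filling radius and thick points}

Let $M$ be a closed connected oriented Riemannian $n$--manifold, $n \geq 2$.
Write $d_x = \dist(x,\cdot)$, and let $\kappa \co M \to \ell^{\infty}(M)$ be the isometric embedding $x \mapsto d_x$.
The \emph{filling radius} is the infimum of those $\rho$ for which $\kappa_*[M]$ vanishes in the integral homology of the $\rho$--neighborhood of $\kappa(M)$.

In this section and the next, $M$ is scaled so that $\fillrad M = 1$.
Put $V = V(M)$, so that $\vol M \leq V$ and $V \geq 2$.
The letters $C, c_0, c_1, c_2$ denote positive constants depending only on $n$, and $C$ may change from line to line.
A quantity is \emph{polynomially bounded} if it is at most $V^C$.
A number $t>0$ is \emph{small} if $t \leq V^{-C}$ for a sufficiently large $C$.
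Balls are closed.

Integral currents will be used in finite-dimensional spaces $E=\ell^{\infty}_k$, with the mass $\mass$ and mass measure $\| \cdot \|$ of Ambrosio and Kirchheim \cite{ak}.
Thus $1$--Lipschitz maps do not increase mass, the slicing and compactness theorems hold, and
$$\left| T(f \, d\pi_1 \wedge \dots \wedge d\pi_j) \right| \leq \prod_i \lip (\pi_i) \int |f| \, d\|T\|.$$
For an integral cycle $T$, let $\fillvol T$ be the least mass of an integral current with boundary $T$.
The following standard facts \cite{gromov, wengeriso} hold for integral $j$--cycles with $1 \leq j \leq n$, and their constants are independent of $k$.
\begin{enumerate}
\item[(F1)] $\fillvol T \leq C\, \mass(T)^{(j+1)/j}$.
\item[(F2)] If $f \co E \to E$ is $1$--Lipschitz and moves the points of $\spt T$ by at most $\rho$, then $\fillvol (T - f_{\#}T) \leq C \rho\, \mass(T)$.
\item[(F3)] A least-mass filling of $T$ lies within distance $C (\fillvol T)^{1/(j+1)}$ of $\spt T$.
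\end{enumerate}
The last follows from the first: in balls missing $\spt T$, the mass $a(\rho)$ of such a filling satisfies $a \leq C (a')^{(j+1)/j}$.

Let $P \subset M$ be a finite $\xi$--dense set, with $\xi \leq 1/10$.
Put $E = \ell^{\infty}(P)$, and define $\iota \co M \to E$ by $\iota(y) = d_y|_P$.
This map is $1$--Lipschitz, is isometric on $P$, and shortens distances by at most $2\xi$.
The cycle $S = \iota_{\#}[M]$ satisfies $\|S\| \leq \iota_{\#} \vol$ and
\begin{equation}\label{e:fill}
\fillvol S \geq c_0.
\end{equation}
To see this, extend $\kappa \circ \iota^{-1}$ from $\iota(P)$ to a $1$--Lipschitz map $e \co E \to \ell^{\infty}(M)$, one coordinate at a time.
Then $e \circ \iota$ is within $2\xi$ of $\kappa$.
If \eqref{e:fill} failed, then by (F3) the class $\iota_*[M]$ would vanish in the open $\frac12$--neighborhood of $\iota(M)$, whose homology is computed by integral currents \cite{ff}.
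Applying $e$ would give $\fillrad M \leq \frac12 + 2\xi < 1$.

\begin{definition}
Let $m = 2(n+2)(2n+1)$.
A point $y \in M$ is \emph{$t$--thick} if $\vol B(y,\rho) \geq \rho^m$ for all $0 < \rho \leq t$.
The set of $t$--thick points is denoted by $T_t$.
\end{definition}

The set $T_t$ is compact and invariant under $\isom M$, and it grows as $t$ decreases.
For $\rho \leq t$, any subset of $T_t$ is covered by at most $V\rho^{-m}$ balls of radius $2\rho$ centered in that subset.

The next proposition says that the thick points carry the fundamental class.
It is a variant of Gromov's construction of regular cycles \cite{gromov} and of Wenger's decomposition of currents \cite{wengercpt}.

\begin{proposition}\label{p:thick}
Let $t$ be small.
For all sufficiently small $\xi$, depending on $M$ and $t$, there are integral currents $Z$ and $R$ in $E$ such that
$$S = Z + \partial R, \qquad \mass(Z) \leq V, \qquad \mass(R) \leq t^2 V,$$
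and $\spt Z$ lies within distance $2t$ of $\iota(T_t)$.
\end{proposition}

\begin{proof}
Put $\lambda = t^2$, and choose $(Z,R)$ to minimize $\mass(Z) + \mass(R)/\lambda$ among integral decompositions $S = Z + \partial R$.
A minimizer exists by compactness, since $E$ admits a $1$--Lipschitz retraction onto a cube containing $\iota(M)$.
Comparison with $(S,0)$ gives the mass bounds.
Fix $z \in \spt Z$ and write $B_{\rho} = B(z,\rho)$.

First, $a(\rho) = \|Z\|(B_{\rho})$ satisfies
\begin{equation}\label{e:density}
a(\lambda) \geq c_2 \lambda^n.
\end{equation}
For almost every $\rho$, the boundary of $Z \res B_{\rho}$ has mass at most $a'(\rho)$.
Suppose that at such a radius $a \leq c_1 \lambda^n$ and $a' \leq c_1 a^{(n-1)/n}$.
If $c_1$ is small enough, (F1) fills this boundary by a current $Y$ of mass at most $a/4$, and then fills $Z \res B_{\rho} - Y$ by a current $Q$ of mass at most $\lambda a/4$.
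The pair $(Z - \partial Q, R + Q)$ contradicts minimality.
So either $a(\lambda) > c_1\lambda^n$, or $(a^{1/n})' \geq c_1/n$ almost everywhere on $(0,\lambda)$.
This proves \eqref{e:density}.

Next, every integral decomposition $S = Z' + \partial R'$ satisfies
\begin{equation}\label{e:local}
\|Z'\|(B_t) + t^{-2}\|R'\|(B_t) \geq 2t^{2n+1}.
\end{equation}
Let $u(\rho) = \|Z\|(B_{\rho}) + \|R\|(B_{\rho})/\lambda$, and define $w(\rho)$ likewise from $(Z',R')$.
Replacing $R$ by $R'$ inside $B_{\rho}$ replaces $Z$ by $Z'$ there, and adds a slice of $R - R'$.
Minimality and the slicing inequality give $u \leq w + \lambda(u+w)'$ almost everywhere.
The non-decreasing function $g = u + w - 2w(t)$ therefore satisfies $g \leq \lambda g'$ on $(0,t)$.
Since $g(t) \leq V$, it follows that $g(\lambda) \leq V e^{1-1/t}$.
By \eqref{e:density},
$$c_2 t^{2n} \leq u(\lambda) \leq 2w(t) + Ve^{1-1/t},$$
which implies \eqref{e:local} for small $t$.

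Now put $t_0 = t$ and $t_{j+1} = t_j^{n+2}$.
Since $M$ is smooth and compact, there is a $J$ such that $\vol B(y,\rho) \geq \rho^m$ for all $y \in M$ and $\rho \leq 4t_J$.
Assume that $\xi \leq t_J/2$, and let $(Z_j,R_j)$ be a minimizer for the parameter $t_j$, with $(Z_0,R_0) = (Z,R)$.
Note that
$$t_j^{-2}\,\mass(R_{j+1}) \leq t_j^{2n+2}V \leq t_j^{2n+1}.$$
So \eqref{e:local} shows that each point of $\spt Z_j$ is within $t_j$ of $\spt Z_{j+1}$.

Starting from any $z_0 \in \spt Z$, choose $z_j \in \spt Z_j$ with $|z_{j+1} - z_j| \leq t_j$.
Applied to $(S,0)$, the inequality \eqref{e:local} gives $\|S\|(B(z_j,t_j)) \geq t_j^{2n+1}$.
In particular there is a $y \in M$ with $|\iota(y) - z_J| \leq t_J$, and hence $|\iota(y) - z_j| \leq 2t_j$ for all $j \leq J$.
Then $\iota^{-1}B(z_j,t_j) \subset B(y,4t_j)$, so $\vol B(y,4t_j) \geq t_j^{2n+1}$.
If $4t_J \leq \rho \leq t$, choose $j<J$ with $4t_{j+1} \leq \rho \leq 4t_j$.
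As $t_j \geq \rho^2$,
$$\vol B(y,\rho) \geq t_j^{(n+2)(2n+1)} \geq \rho^m.$$
Thus $y \in T_t$.
\end{proof}

For Lipschitz functions $u_0, \dots, u_n$ on $M$, write
$$\Omega(u_0, \dots, u_n) = \int_M u_0 \, du_1 \wedge \dots \wedge du_n.$$
By Stokes' theorem $\Omega$ is alternating.
So, if $u,v \co M \to \rrr^{n+1}$ have $L$--Lipschitz coordinates,
\begin{equation}\label{e:stable}
|\Omega(u) - \Omega(v)| \leq (n+1) L^n V \|u - v\|_{\infty}.
\end{equation}

\begin{corollary}\label{c:forms}
If $t$ is small, $u_0$ is $L$--Lipschitz and $u_1, \dots, u_n$ are $1$--Lipschitz, then
$$|\Omega(u_0, \dots, u_n)| \leq \Big( \sup_{T_t} |u_0| + 3Lt \Big) V.$$
\end{corollary}

\begin{proof}
Extend each $u_i$ from $P \cong \iota(P)$ to a function $\hat{u}_i$ on $E$ with the same Lipschitz constant.
Evaluating $S = Z + \partial R$ on $\hat{u}_0 \, d\hat{u}_1 \wedge \dots \wedge d\hat{u}_n$ gives
$$|\Omega(\hat{u} \circ \iota)| \leq \Big(\sup_{T_t}|u_0| + 2L\xi + 2Lt\Big)V + Lt^2V.$$
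Let $\xi \to 0$ and use \eqref{e:stable}.
\end{proof}

\begin{corollary}\label{c:coords}
There are a small $t_*$ and points $x_1, \dots, x_k \in T_{t_*}$, with $1/t_*$ and $k$ polynomially bounded, such that $F = (d_{x_1}, \dots, d_{x_k}) \co M \to \ell^{\infty}_k$ satisfies $\fillvol F_{\#}[M] \geq c_0/2$.
\end{corollary}

\begin{proof}
For small $t$, the set $T_t$ is non-empty by \eqref{e:fill} and Proposition \ref{p:thick}.
Let $x_1, \dots, x_k$ be $2t$--dense in $T_t$, with $k \leq Vt^{-m}$, and include these points in $P$.
The coordinate projection $\pi \co E \to \ell^{\infty}_k$ satisfies $\pi \circ \iota = F$ and is isometric on the points $\iota(x_i)$.
So there is a $1$--Lipschitz map $e \co \ell^{\infty}_k \to E$ such that $e \circ \pi$ fixes these points.
Then $e \circ \pi$ moves $\spt Z$ by at most $8t$, and (F2) gives
\begin{align*}
c_0 \leq \fillvol S &\leq \fillvol F_{\#}[M] + \fillvol (Z - (e \circ \pi)_{\#}Z) + 2\,\mass(R) \\
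&\leq \fillvol F_{\#}[M] + CtV.
\end{align*}
Take $t_*=t$ to be a suitable negative power of $V$.
\end{proof}

\section{Detecting symmetries with finitely many points}

The purpose of this section is to prove the following theorem.
The normalization $\fillrad M = 1$ remains in force.

\begin{theorem}\label{t:points}
There are points $x_0, \dots, x_n \in M$ and numbers $\delta = V^{-C}$ and $D = D(n)$ with the following properties.
For $g \in \isom M$ put $\|g\| = \max_i \dist(x_i, gx_i)$, and let $\Gamma \subset \isom M$ be a finite subgroup.
\begin{enumerate}
\item[(a)] If $\|g\| \leq \delta$ for all $g \in \Gamma$, then $|\Gamma| \leq 1/\delta$.
\item[(b)] For each $0 < \rho \leq \delta$, at least $\rho^D|\Gamma|$ elements of $\Gamma$ satisfy $\|g\| \leq \rho$.
\end{enumerate}
\end{theorem}

It is essential that the number of points be independent of $V$, since it enters the exponent $D$.
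The $k$ points of Corollary \ref{c:coords} will be reduced to $n+1$ by using the linearity of $\Omega$.

The first step passes from integral fillings to differential forms.
It is a randomized Federer--Fleming deformation \cite{ff}, arranged so that the loss is polynomial in $k$.
For a much finer study of the role of coefficients in filling problems in a fixed dimension, see Young \cite{young}.

\begin{lemma}\label{l:form}
There are points $x_1, \dots, x_n \in T_{t_*}$, a polynomially bounded $L \geq 1$, and an $L$--Lipschitz function $f \co M \to [-1,1]$ such that
$$\Omega(f, d_{x_1}, \dots, d_{x_n}) \geq 1/L.$$
\end{lemma}

\begin{proof}
Let $F$ be the map of Corollary \ref{c:coords}.
By the Cauchy--Binet formula, the mass of the current defined by a Lipschitz map $\Phi$ from a $j$--dimensional domain to $\ell^{\infty}_k$ is at most $\sum_{|I|=j} \int |d\Phi_I|$, where $d\Phi_I = \bigwedge_{i \in I} d\Phi_i$.

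Let $\epsilon=\epsilon(n) \in (0,1)$ be fixed below, and put $\tau = \epsilon/(k^{n+1}V)$ and $b = \tau - \tau^2$.
Let $\chi \co \rrr \to \rrr$ be the continuous function which, for each $j \in \zzz$, equals $j\tau$ on the \emph{plateau} $[j\tau, j\tau + b]$ and has slope $1/\tau$ on the \emph{ramp} $(j\tau + b, (j+1)\tau)$.
Choose $s$ uniformly at random in $[0,\tau)^k$, and set
$$F^s_i = s_i + \chi(F_i - s_i).$$
Then $|F^s - F| \leq \tau$ and $dF_i^s = \gamma_i \, dF_i$ almost everywhere.
At each point of $M$ the $\gamma_i$ are independent, and each equals $1/\tau$ with probability $\tau$ and is zero otherwise.
In particular they have mean $1$.
Hence the straight homotopy from $F$ to $F^s$ has expected mass at most $k^{n+1}\tau V = \epsilon$.

To estimate the mass of $F^s_{\#}[M]$, divide $M$ according to the set of indices with $\gamma_i \neq 0$.
Where there are fewer than $n$ such indices, there is no contribution.
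Where there are more than $n$, the expected contribution is at most
$$k^n \cdot \tau^{-n} \cdot k\tau^{n+1} \cdot V = \epsilon.$$

Consider the part where the set of indices is a given $I$ with $|I| = n$.
Write points of $\rrr^k$ as $z=(z_I,z')$, write $F = (F_I,F')$, and put $Q = [0,b]^{k-n}$.
For almost every $z$, let $a_I(z)$ be the number of points $y \in M$ with $F_I(y) = z_I$ and $F'(y) \in z' + Q$, counted with the sign of the Jacobian of $F_I$.
Divide this part of $M$ further by specifying a ramp for each $i \in I$ and a plateau for each $i \notin I$.
Each piece is mapped by $F^s$ into a coordinate $n$--plane, and defines a current of mass
$$\tau^{-n} \int |a_I(z_I, s' + \tau j')| \, dz_I.$$
Here $j' \in \zzz^{k-n}$ labels the plateaus, and the integral is over the product of the shifted ramps.
A given $z_I$ lies in some such product with probability $\tau^n$.
So the expected sum of these masses is $\tau^{n-k}\|a_I\|_{L^1}$.

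Suppose that $\tau^{n-k}\|a_I\|_{L^1} \leq \epsilon k^{-n}$ for every $I$.
Then, for some $s$, both the homotopy and $F^s_{\#}[M]$ have mass at most $3\epsilon$.
By (F1),
$$c_0/2 \leq \fillvol F_{\#}[M] \leq 3\epsilon + C\epsilon^{(n+1)/n}.$$
Fix $\epsilon$ so that this is false.
There are then a set $I$ and a smooth function $g \co \rrr^k \to [-1,1]$ with $\tau^{n-k}\int g a_I > \epsilon k^{-n}$.

Let $h(z)$ be the average of $g(z_I, z' - q)$ over $q \in Q$.
Since $b \leq \tau$, the area formula gives
$$\int_M (h \circ F) \, dF_I = b^{n-k} \int g a_I \geq \epsilon k^{-n}.$$
For $i \notin I$ one has $|\partial_i h| \leq 2/b \leq 4/\tau$, and only these derivatives occur in $d(h \, dz_I)$.
By Stokes' theorem, replacing $F$ by a translate $F + v$ changes the left-hand side by at most $4(n+1)k|v|V/\tau$.
Choose $\sigma$ so that this bound equals $\epsilon k^{-n}/2$ when $|v| = \sigma$.
Let $f$ be the average of $h \circ (F + v)$ over $v \in [0,\sigma]^k$.
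Then $|f| \leq 1$, $\lip f \leq 2k/\sigma$, and $\int_M f \, dF_I \geq \epsilon k^{-n}/2$.
Relabel the points indexed by $I$ as $x_1, \dots, x_n$.
\end{proof}

The function $f$ still depends on all $k$ points.
It will be replaced by a function depending on only one, by means of a partition of unity whose normalizing factor is invariant under all isometries.

\begin{lemma}\label{l:map}
There are a polynomially bounded $\Lambda \geq 1$, points $x_0, \dots, x_n \in T_{1/\Lambda}$, and a $\Lambda$--Lipschitz map $u \co M \to \ell^{\infty}_{n+1}$ such that $|\Omega(u)| \geq 1/\Lambda$ and
$$\|u \circ g^{-1} - u\|_{\infty} \leq \Lambda \max_i \dist(x_i, gx_i) \quad \text{for all } g \in \isom M.$$
\end{lemma}

\begin{proof}
Take $f$, $L$ and $x_1, \dots, x_n$ from Lemma \ref{l:form}.
Let $\epsilon$ be small, and put $t = \epsilon^4 \leq t_*$.
Choose a $2t$--dense set $y_1, \dots, y_l$ in $T_t$, with $l \leq t^{-m-1}$.
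Let $\nu$ be the sum of the $l$ invariant probability measures on the orbits of the $y_i$ under $\isom M$.
Each orbit is covered by at most $t^{-m-1}$ balls of radius $2t$ centered on it, so
$$\nu(B(x,2t)) \geq t^{m+1} \quad \text{for } x \in \spt \nu.$$
For $x \in \spt \nu$ and $y \in M$, define
$$w(x,y) = e^{-\dist(x,y)/\epsilon^2}, \quad W(y) = \int w(x,y) \, d\nu(x), \quad \phi_x(y) = \frac{w(x,y)}{W(y)}.$$
Then $\int \phi_x \, d\nu(x) = 1$ and $\phi_x \circ g^{-1} = \phi_{gx}$.
The function $\log \phi_x(y)$ is $\epsilon^{-2}$--Lipschitz in $x$ and $2\epsilon^{-2}$--Lipschitz in $y$.
Integration over $B(x,2t)$ gives $W(y) \geq t^{m+2}w(x,y)$.
Hence $\phi_x \leq t^{-m-2}$ everywhere, and $W \geq t^{m+3}$ on $T_t$.

The function $\tilde{f} = \int f(x) \phi_x \, d\nu(x)$ is $2\epsilon^{-2}$--Lipschitz.
For $y \in T_t$,
$$\int_{\{\dist(x,y) \geq \epsilon\}} \phi_x(y) \, d\nu(x) \leq t^{-2m-4}e^{-1/\epsilon} \leq \epsilon,$$
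so $|\tilde{f} - f| \leq (L+2)\epsilon$ on $T_t$.
By Corollary \ref{c:forms},
$$|\Omega(\tilde{f} - f, d_{x_1}, \dots, d_{x_n})| \leq \left( (L+2)\epsilon + 3(L + 2\epsilon^{-2})\epsilon^4 \right) V.$$
Fix $\epsilon$ to be a negative power of $V$ for which this is at most $1/(2L)$.
Then $\Omega(\tilde{f}, d_{x_1}, \dots, d_{x_n}) \geq 1/(2L)$.

Since $|f| \leq 1$ and $\nu$ has total mass $l$, there is an $x_0 \in \spt \nu$ for which the map $u = (\phi_{x_0}, d_{x_1}, \dots, d_{x_n})$ satisfies $|\Omega(u)| \geq 1/(2Ll)$.
All the $x_i$ lie in $T_t$, and
$$u \circ g^{-1} = (\phi_{gx_0}, d_{gx_1}, \dots, d_{gx_n}).$$
The remaining assertions follow from the bounds on $\phi_x$ and its logarithm.
\end{proof}

The averaging argument which completes the proof follows the classical approach to Newman's theorem \cite{newman, dress}, with the isoperimetric inequality in place of a degree.

\begin{proof}[Proof of Theorem \ref{t:points}]
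Take the points and the map $u$ from Lemma \ref{l:map}.
Suppose that $\|g\| \leq \delta$ on $\Gamma$, and let $H \subset \Gamma$ be the orientation-preserving subgroup.
The average $\bar{u}$ of the maps $u \circ h$, for $h \in H$, is $H$--invariant and $\Lambda$--Lipschitz, and lies within $\Lambda\delta$ of $u$.
For small $\delta$, \eqref{e:stable} gives $|\Omega(\bar{u})| \geq 1/(2\Lambda)$.

Since $M$ is connected, $H$ acts freely outside a null set, and has a Borel fundamental domain $U$ there of volume $\vol M/|H|$.
The integer rectifiable current $Y = \bar{u}_{\#}[U]$ satisfies $|H| \cdot Y = \bar{u}_{\#}[M]$.
It is therefore an integral cycle, of mass at most $\Lambda^nV/|H|$.
By (F1),
$$\frac{1}{2\Lambda} \leq |\Omega(\bar{u})| \leq |H| \fillvol Y \leq C |H|^{-1/n} (\Lambda^nV)^{(n+1)/n}.$$
So $|\Gamma| \leq 2|H|$ has a polynomial bound which does not involve $\delta$.
Decreasing $\delta$ proves (a).

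Assume also that $\delta \leq \min\{1/\Lambda, 1/V, 1/4\}$.
For $\rho \leq \delta$, the orbit of each $x_i$ is covered by at most $V(4/\rho)^m \leq \rho^{-2m-1}$ balls of radius $\rho/2$.
This divides $\Gamma$ into at most $\rho^{-D}$ classes, where $D = (2m+1)(n+1)$, such that $\|g^{-1}g'\| \leq \rho$ whenever $g$ and $g'$ are in the same class.
Translating the largest class proves (b).
\end{proof}

\section{Abelian subgroups}

The rest of the proof of the Main Theorem is group theory.

\begin{definition}
A \emph{norm} on a finite group $\Gamma$ is a non-negative function with $\|1\| = 0$, $\|g^{-1}\| = \|g\|$ and $\|gh\| \leq \|g\| + \|h\|$.
Write $B_{\rho} = \{ g : \|g\| \leq \rho\}$.
For $0 < \delta \leq 1/2$, the normed group is \emph{$(\delta,D)$--regular} if
\begin{enumerate}
\item[(a)] every subgroup contained in $B_{\delta}$ has order at most $1/\delta$;
\item[(b)] $|B_{\rho}| \geq \rho^D|\Gamma|$ for all $0 < \rho \leq \delta$.
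\end{enumerate}
\end{definition}

\begin{theorem}\label{t:group}
A $(\delta,D)$--regular group has an abelian subgroup of index at most $\delta^{-C(D)}$ which is generated by at most $C(D)$ elements.
\end{theorem}

In the proof, \emph{polynomially bounded} will mean at most $\delta^{-C(D)}$.

A \emph{$K$--approximate group} is a finite symmetric subset $A$ of a group, containing the identity, such that $A^2 \subset XA$ for a symmetric set $X \subset A^3$ with $|X| \leq K$.
Two structure theorems for such sets are needed.
\begin{enumerate}
\item[(A1)] (Breuillard--Green--Tao \cite[Theorem 1.6]{bgt}.) There are subgroups $H \unlhd \Gamma_0$ such that $H \subset A^4$, the set $A$ is covered by $C(K)$ cosets of $\Gamma_0$, and $\Gamma_0/H$ is nilpotent, with step and number of generators at most $C(K)$.
\item[(A2)] (Green--Ruzsa \cite{gr}; see \cite[Theorem 2.2]{bgt}.) If the ambient group is abelian, then $A+A+A+A$ contains a set
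$$\Pi = H + \Big\{ \sum_{i=1}^r e_iu_i : e_i \in \zzz,\ |e_i| \leq N_i \Big\},$$
where $H$ is a subgroup, the $N_i$ are positive integers, $r \leq C(K)$, and $|\Pi| \geq |A|/C(K)$.
\end{enumerate}

Subgroups are given the restricted norm.
In a quotient, the norm of a coset is the least norm of its elements.
Property (b) clearly passes to all quotients.

\begin{lemma}\label{l:inherit}
Let $\Gamma$ be $(\delta,D)$--regular.
Every subgroup is $(\delta,2D)$--regular.
If $H \unlhd \Gamma$, then $\Gamma/H$ is $(\delta/(4|H|), D)$--regular.
\end{lemma}

\begin{proof}
Given a subgroup $\Gamma_0$, some left coset of it contains at least $(\rho/2)^D|\Gamma_0|$ elements of $B_{\rho/2}$.
Translating them gives $|B_{\rho} \cap \Gamma_0| \geq \rho^{2D}|\Gamma_0|$.

For the quotient, put $\rho = \delta/(4|H|)$, and let $L \supset H$ be a subgroup contained in $HB_{\rho}$.
Then $L$ is a union of $|H|$ sets, within each of which $\|g^{-1}g'\| \leq 2\rho$.
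So the subgroup $L_0$ generated by $L \cap B_{2\rho}$ has index at most $|H|$ in $L$.
The partial products of a shortest word in these generators visit each of the sets at most twice.
Hence $L_0 \subset B_{4|H|\rho} = B_{\delta}$, and $|L/H| \leq |L_0| \leq 1/\delta$.
\end{proof}

\begin{lemma}\label{l:approx}
If $\Gamma$ satisfies \textup{(b)} and $\rho \leq \delta/5$, then $B_{\rho}$ contains a $K$--approximate group $A$ with $K = 2 \cdot 5^{4D}$ and $|A| \geq \rho^{2D}|\Gamma|$.
\end{lemma}

\begin{proof}
Let $j = \lfloor \log_5 (1/\rho) \rfloor \geq 1$.
Since $5^{-j}\rho \geq \rho^2$ and $\rho^{-2D} \leq 5^{4Dj}$, some $r = 5^{-i}\rho$ with $1 \leq i \leq j$ satisfies $|B_{5r}| \leq 5^{4D}|B_r|$.
Put $A = B_{2r}$, and let $X \subset A^2$ be maximal such that the sets $xB_r$ are disjoint.
Then $|X| \leq 5^{4D}$ and $A^2 \subset XA$.
Replace $X$ by $X \cup X^{-1}$.
\end{proof}

The passage from nilpotent to abelian groups rests on the next lemma, which uses (b) at two different scales.

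\begin{lemma}\label{l:nilpotent}
Let $\Gamma$ be $(\delta,D)$--regular, nilpotent of step $s \geq 2$, and generated by $q$ elements.
Then the last non-trivial term $\Gamma_s$ of its lower central series has order at most $\delta^{-C(D,q,s)}$.
\end{lemma}

\begin{proof}
Polynomial bounds may here depend on $q$ and $s$.
Write the abelianization $\Delta$ of $\Gamma$ additively.
The iterated commutator induces a map $\beta \co \Delta^s \to \Gamma_s$ which is a homomorphism in each variable.
If all its arguments have norm at most $\rho$, then its value has norm at most $4^s\rho$.

Let $r_0$ be the bound on $r$ in (A2) for $K = 2 \cdot 5^{4D}$, and put $\rho = \delta/(4^s(r_0+1))$.
Apply Lemma \ref{l:approx} to $\Delta$ with radius $\rho/4$, and then (A2).
This gives $\Pi \subset B_{\rho} \subset \Delta$ with $|\Pi| \geq |\Delta|/W$, for a polynomially bounded integer $W$.

The subgroup $\Delta_0$ generated by $\Pi$ has index at most $W$.
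Each of its elements is a sum of at most $3W$ elements of $\Pi$, since otherwise elements of word length $0, 3, \dots, 3W$ would give $W+1$ disjoint translates of $\Pi$.
Put $p_i = N_iu_i \in \Pi$.
Dividing the coefficient of $u_i$ by $N_i$ with remainder, every element of $\Delta_0$ can be written as
\begin{equation}\label{e:generate}
p + \sum_{i=1}^r a_ip_i, \qquad p \in \Pi, \quad |a_i| \leq 3W.
\end{equation}

For any $g \in \Delta$ and $\eta \leq \delta$, there is an integer $1 \leq j \leq (2/\eta)^D$ with $\|jg\| \leq \eta$.
This follows from (b) and the pigeonhole principle, applied to the translates $jg + B_{\eta/2}$.
So any $g_1, \dots, g_s \in \Delta$ have multiples $v_i = j_ig_i$, with the $j_i$ positive and polynomially bounded, such that
$$\|v_1\| \leq \frac{\rho}{3W}, \qquad v_2 \in \Delta_0, \qquad \|v_i\| \leq \rho \quad (i \geq 3).$$

Let $z = \beta(v_1, \dots, v_s)$.
For any integer $j$, writing $jv_2$ in the form \eqref{e:generate} gives
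$$z^j = \beta(v_1, p, v_3, \dots, v_s) \prod_{i=1}^r \beta(a_iv_1, p_i, v_3, \dots, v_s).$$
Every argument on the right has norm at most $\rho$, so $\|z^j\| \leq \delta$.
By (a), $z$ has order at most $1/\delta$.
Therefore $\beta(g_1, \dots, g_s)$ has order at most $j_1 \cdots j_s/\delta$.
The group $\Gamma_s$ is abelian and generated by $q^s$ such elements.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:group}]
Apply Lemma \ref{l:approx} with $\rho = \delta/5$, and then (A1).
The resulting subgroup $\Gamma_0$ has polynomially bounded index, and $H \subset B_{\delta}$ has order at most $1/\delta$.
By Lemma \ref{l:inherit}, the nilpotent group $\Gamma_0/H$ is $(\delta',2D)$--regular with $1/\delta'$ polynomially bounded.

By Lemmas \ref{l:nilpotent} and \ref{l:inherit}, the step can be lowered by dividing out a subgroup of polynomially bounded order, and the quotient is again regular with polynomial bounds.
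After at most $C(D)$ repetitions, one obtains $H' \unlhd \Gamma_0$ of polynomially bounded order $h$ such that $\Gamma_0/H'$ is abelian with $q \leq C(D)$ generators.

Lift these generators, and let $X \subset \Gamma_0$ be the subgroup which the lifts generate.
It has index at most $h$.
Each lift has at most $h$ conjugates in $X$, so the center $Z$ of $X$ has index at most $h^q$ in $X$.
The image of $Z$ in $\Gamma_0/H'$ is generated by $q$ elements.
Their lifts to $Z$ generate an abelian subgroup of index at most $h$ in $Z$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Part (2) follows from Theorems \ref{t:points} and \ref{t:group}.

For part (1), call a quantity \emph{bounded} if it is bounded in terms of $n$.
The group $G = \isom M$ is a compact Lie group of dimension at most $n(n+1)/2$.
Write its identity component as $G^0 = TK$, with $T$ a torus central in $G^0$ and $K$ connected and semisimple.
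There are finitely many possibilities for $K$.

Some finite subgroup of $G$ meets every component \cite[Lemme 5.11]{borelserre}.
By (2), there is then a finite abelian group $A$, with a bounded number $q$ of generators, such that $G_1 = AG^0$ has index at most $V(M)^C$.
Finite subgroups of $\mathrm{Aut}(T)$ have bounded order by Minkowski's theorem, and so does $\mathrm{Out}(K)$.
After passing to a subgroup of bounded index, $A$ centralizes $T$ and acts on $K$ by inner automorphisms.
Then $G_1/K$ is abelian, and $G_1 = LK$, where $L$ is the centralizer of $K$ in $G_1$.

The commutators of $L$ lie in $L \cap K = Z(K)$, which has bounded order.
Since $L$ is generated by its central subgroup $T \cdot Z(K)$ and $q$ further elements, its center $Z$ has index at most $|Z(K)|^q$.
So $G_2 = ZK$ has bounded index in $G_1$.

The compact abelian group $G_2/K$ embeds in a torus of dimension $\dim T + q$.
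The group $K$ has a faithful unitary representation of bounded dimension.
On each irreducible summand, $Z \cap K = Z(K)$ acts by a character, and extending this character to $Z$ extends the summand to $G_2$.
Together, these give a faithful representation of $G_2$ of bounded dimension.
As $V(M) \geq 2$, bounded factors in the index can be absorbed into the exponent.
\end{proof}

\section{Consequences and examples}

In this section all manifolds are closed and connected, of dimension $n \geq 2$, and $c$ and $C$ depend only on $n$.
The first consequence addresses the question raised in \cite{harvey}.

\begin{corollary}[Semicontinuity without curvature]\label{c:semicont}
Let $M_i$ be orientable, with $\vol M_i \leq v$ and $\fillrad M_i \geq r>0$, and let $G_i \subset \isom M_i$ be closed subgroups.
Suppose that $(M_i,G_i) \to (X,G)$ in the equivariant Gromov--Hausdorff topology, where $X$ is compact and $G$ is a Lie group.
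Then, for large $i$, the convergence is given by homomorphisms $G_i \to G$ whose kernels have order at most $(2 + v/r^n)^c$.
In particular, $\dim G_i \leq \dim G$.
\end{corollary}

\begin{proof}
By the Main Theorem of \cite{harvey}, convergence of compact Lie groups of bounded dimension to a compact Lie group is eventually by homomorphisms.
The diameters of the orbits of the kernels tend to zero.
By Theorem \ref{t:points}(a), for large $i$ every finite subgroup of the kernel satisfies the stated bound.
So the kernel contains no circle, and is itself finite.
\end{proof}

The isometry group of a non-orientable manifold embeds in that of its orientation cover, by taking orientation-preserving lifts.
Gromov \cite{gromov} showed that $\inj M \leq C \fillrad M$.
He also showed that $\sys M \leq 6 \fillrad M$ if $M$ is \emph{essential}, that is, if $[M]$ is non-zero in $H_n(\pi_1M;\zzz)$.
Here $\sys M$ is the length of a shortest non-contractible loop.
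These facts give the following.

\begin{corollary}\label{c:systole}
The Main Theorem holds for every $M$, orientable or not, with $\inj M$ in place of $\fillrad M$.
It holds with $\sys M$ in place of $\fillrad M$ if $M$ is aspherical, or orientable and essential.
\end{corollary}

One more standard way to bound the filling radius will be used.
Let $f$ be a continuous map from $M$ to a round sphere which sends every set of diameter at most $2\rho$ into an open hemisphere.
Averaging $f$ with a partition of unity subordinate to the open $\rho$--balls about points of $\kappa(M)$ extends it, up to homotopy, to their union.
Therefore $\fillrad M \geq \rho$ whenever $M$ has a map of non-zero degree to a product of spheres whose components have this property.

\subsection{Ricci curvature}

\begin{corollary}\label{c:ricci}
If $\ric M \geq -(n-1)$ and $\diam M \leq 1$, then both conclusions of the Main Theorem hold with index at most $C(\vol M)^{-c}$.
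\end{corollary}

\begin{proof}
Put $v = \vol M$, and pass to the orientation cover if necessary.
Then unit balls have volume at least $v$, and the total volume is at most $C$.
It is enough to show that $\fillrad M \geq v^c/C$.
This follows from two facts about oriented $n$--manifolds with $\ric \geq -(n-1)$.

First, there are $v_0, \theta > 0$, depending only on $n$, such that if $\vol B(x,1) \leq v_0$, then some ball with radius $r \in [\theta, 1/2]$ has volume at least $2r^n\vol B(x,1)$.
Otherwise there would be a collapsed limit space whose renormalized limit measure gives at most $2r^n$ to every open ball of radius $r \leq 1/2$.
This space would have Hausdorff dimension at least $n$, whereas collapsed limits have dimension at most $n-1$ \cite[Theorem 3.1]{cc}.

Second, if $\vol B(x,1) \geq v_0$, then the filling radius is at least some $\rho(n) > 0$.
Indeed, any pointed limit of such manifolds has a point with tangent cone $\rrr^n$ \cite{cc}.
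By the Reifenberg theorem of \cite[Appendix 1]{cc}, the approximating manifolds eventually contain an open neighborhood of a ball of fixed radius which is mapped onto a Euclidean ball by a homeomorphism, with additive distortion as small as desired relative to the radius.
Collapsing everything outside a smaller concentric ball gives a map of degree $\pm 1$ to $S^n$ to which the criterion above applies uniformly.

Starting from a unit ball, apply the first fact and rescale, repeatedly.
The volume of the chosen unit ball doubles each time, so it exceeds $v_0$ after $j \leq 1+ \max\{0,\log_2(v_0/v)\}$ steps.
The second fact gives $\fillrad M \geq \rho(n)\theta^j$.
\end{proof}

In particular, if $\ric M \geq 0$ and the universal cover $\tilde{M}$ is compact, then $\pi_1M$ has an abelian subgroup of index at most
$$C \left( \frac{(\diam \tilde{M})^n}{\vol \tilde{M}} \right)^{c}.$$
Bru\`e, Naber and Semola \cite{bns} have shown that this index is not bounded in terms of $n$.
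The universal covers in any such family must therefore collapse at a polynomial rate in the index.

\subsection{Highly symmetric manifolds}

The following examples use the actions of finite Heisenberg groups on line bundles over tori, as in \cite{cps}.

\begin{proposition}\label{p:sharp}
Let $k = \lfloor n/2 \rfloor$.
For every prime $p$ there is an orientable $n$--manifold $M$ with $V(M) \leq Cp$ and a finite group of isometries in which every abelian subgroup has index at least $p^k$.
Hence $c(n) \geq \lfloor n/2 \rfloor$ in the Main Theorem.
\end{proposition}

\begin{proof}
Suppose that $n = 2k$.
For $a,b \in \frac{1}{p}\zzz^k$, consider the transformations
$$(x,y,w) \mapsto (x + a,\, y + b,\, e^{2\pi i p\, a \cdot y}w)$$
of $\rrr^k \times \rrr^k \times \ccc$.
In the group which they generate, those with $a,b \in \zzz^k$ form a central subgroup.
Dividing by it gives a line bundle $\mathcal{L}$ over $T = \rrr^{2k}/\zzz^{2k}$, with Chern class $\pm p \sum dx_i \wedge dy_i$, and an action on $\mathcal{L}$ of a group $\Gamma$ of order $p^{2k+1}$.
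The center $\zzz_p$ acts by scalars.
The commutator is a symplectic form on $\Gamma/\zzz_p = \zzz_p^{2k}$, so abelian subgroups have index at least $p^k$.

The group $\zzz_p^{2k}$ acts on $\mathcal{L}^p$, covering a free action on $T$.
So $\mathcal{L}^p$ has an invariant section $\sigma$ transverse to zero, and $\sigma$ must vanish somewhere.
Then $M = \{ w \in \mathcal{L} : w^p = \sigma \}$ is a smooth orientable manifold on which $\Gamma$ acts effectively.
The projection $\pi \co M \to T$ is a branched cover of degree $p$.
Since the fiber over a zero of $\sigma$ is a single point, $M$ is connected.

Give $M$ the pull-back of the flat metric plus a sufficiently small invariant metric.
Then $\vol M \leq p+1$ and $\pi$ is $1$--Lipschitz, so $\fillrad M \geq 1/10$.
For odd $n$, take the product with a circle of length $1$.
\end{proof}

The exponent produced by the proof of the Main Theorem is far larger than this.

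\begin{question}
Does every finite group of isometries of a closed orientable $n$--manifold $M$ have an abelian subgroup of index at most $C(n)V(M)^{n/2}$?
\end{question}

\begin{thebibliography}{99}

\bibitem{ak}
L.~Ambrosio and B.~Kirchheim, \emph{Currents in metric spaces}, Acta Math. \textbf{185} (2000), 1--80.

\bibitem{borelserre}
A.~Borel and J.-P.~Serre, \emph{Th\'eor\`emes de finitude en cohomologie galoisienne}, Comment. Math. Helv. \textbf{39} (1964), 111--164.

\bibitem{bgt}
E.~Breuillard, B.~Green, and T.~Tao, \emph{The structure of approximate groups}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{116} (2012), 115--221.

\bibitem{bns}
E.~Bru\`e, A.~Naber, and D.~Semola, \emph{Compact manifolds with unbounded nilpotent fundamental groups and positive Ricci curvature}, preprint, 2024.

\bibitem{cc}
J.~Cheeger and T.~H.~Colding, \emph{On the structure of spaces with Ricci curvature bounded below. I}, J. Differential Geom. \textbf{46} (1997), 406--480.

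\bibitem{cps}
B.~Csik\'os, L.~Pyber, and E.~Szab\'o, \emph{Diffeomorphism groups of compact 4-manifolds are not always Jordan}, arXiv:1411.7524, 2014.

\bibitem{dress}
A.~Dress, \emph{Newman's theorems on transformation groups}, Topology \textbf{8} (1969), 203--207.

\bibitem{ff}
H.~Federer and W.~H.~Fleming, \emph{Normal and integral currents}, Ann. of Math. (2) \textbf{72} (1960), 458--520.

\bibitem{fy}
K.~Fukaya and T.~Yamaguchi, \emph{The fundamental groups of almost non-negatively curved manifolds}, Ann. of Math. (2) \textbf{136} (1992), 253--333.

\bibitem{gr}
B.~Green and I.~Z.~Ruzsa, \emph{Freiman's theorem in an arbitrary abelian group}, J. Lond. Math. Soc. (2) \textbf{75} (2007), 163--175.

\bibitem{gromov}
M.~Gromov, \emph{Filling Riemannian manifolds}, J. Differential Geom. \textbf{18} (1983), 1--147.

\bibitem{harvey}
J.~Harvey, \emph{Convergence of isometries, with semicontinuity of symmetry of Alexandrov spaces}, arXiv:1501.03948, 2015.

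\bibitem{vl}
W.~van Limbeek, \emph{Symmetry gaps in Riemannian geometry and minimal orbifolds}, arXiv:1405.2291, 2014.

\bibitem{mrw}
M.~Mazur, X.~Rong, and Y.~Wang, \emph{Margulis lemma for compact Lie groups}, Math. Z. \textbf{258} (2008), 395--406.

\bibitem{newman}
M.~H.~A.~Newman, \emph{A theorem on periodic transformations of spaces}, Quart. J. Math. \textbf{2} (1931), 1--8.

\bibitem{nsz}
J.~N\'u\~nez-Zimbr\'on, J.~Santos-Rodr\'iguez, and S.~Zamora, \emph{Non-collapsed eGH convergence and dimension}, arXiv:2509.22821, 2025.

\bibitem{panrong}
J.~Pan and X.~Rong, \emph{Ricci curvature and isometric actions with scaling nonvanishing property}, arXiv:1808.02329, 2018.

\bibitem{sz}
J.~Santos-Rodr\'iguez and S.~Zamora, \emph{On fundamental groups of RCD spaces}, arXiv:2210.07275, 2022.

\bibitem{wengeriso}
S.~Wenger, \emph{Isoperimetric inequalities of Euclidean type in metric spaces}, Geom. Funct. Anal. \textbf{15} (2005), 534--554.

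\bibitem{wengercpt}
S.~Wenger, \emph{Compactness for manifolds and integral currents with bounded diameter and volume}, Calc. Var. Partial Differential Equations \textbf{40} (2011), 423--448.

\bibitem{young}
R.~Young, \emph{Quantitative nonorientability of embedded cycles}, Duke Math. J. \textbf{167} (2018), 41--108.

\bibitem{zamora}
S.~Zamora, \emph{Convergence of symmetries: nilpotency, dimension, and perfectness}, arXiv:2608.30990, 2026.

\end{thebibliography}

\end{document}
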